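\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\def\C{{\mathbb{C}}}
\def\T{{\mathbf{T}}}
\def\cC{{\mathcal{C}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\supp}{supp}
\newcommand{\ip}[2]{\langle #1,#2 \rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\sw}{\mathrm{sw}}

\begin{document}

\title{Explicit tensors of border rank beyond $3n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\eps>0$ we give a polynomial-time construction of $n\times n\times n$ tensors with entries in $\{0,\pm1\}$ whose border rank over the complex numbers is at least $(13/4-\eps)n$. The previous record was $3n-o(n)$, due to Lovitz, who asked whether $3n$ can be exceeded. Our bound holds for all tensors satisfying a spectral expansion condition. As in Dvir's work on dimension expanders, a short decomposition yields a subspace that expands too little. Here that subspace is a module over an exterior algebra, and its expansion is measured by influences.
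\end{abstract}

\section{Overview}

All tensors in this paper are complex. We describe a $(D,n,n)$-tensor $T$ by its slices $T_1,\ldots,T_D$, which are $n\times n$ matrices. Its {\em rank} $R(T)$ is the least $r$ for which we can write
\begin{equation}\label{eq-decomp}
T_a=\sum_{i=1}^r \ell_i(a)\,y_i\beta_i \qquad (a\in[D]),
\end{equation}
with vectors $\ell_i\in\C^D$, column vectors $y_i$ and row vectors $\beta_i$. Its {\em border rank} is the least $r$ for which $T$ is a limit of tensors of rank at most $r$. A family of $(n,n,n)$-tensors is {\em explicit} if a deterministic algorithm prints the $n$th one in time polynomial in $n$. A generic $(n,n,n)$-tensor has border rank about $n^2/3$, but only linear lower bounds are known for explicit families.

Koszul flattenings \cite{LO15} give explicit tensors of border rank $2n-2$ \cite{Lan15}. Landsberg and Micha{\l}ek \cite{LM25} reached $2.02n$, and Lovitz \cite{Lov26} recently reached $3n-11n^{3/4}$. This asymptotically matches the bound for rank in \cite{AFT11}. Lovitz gains about $n$ from border substitution \cite{BL16,LM18} in one factor, and about $2n$ from a Koszul flattening of what remains. Neither part can be improved on its own terms. One factor has only $n$ dimensions to substitute, and Lovitz shows, sharpening \cite{EGOW18,GMOW19}, that no linear flattening proves a bound above $2n-1$. Substituting in all three factors also stops short of $3n$ \cite{LM18}. The first open question in \cite{Lov26} asks for explicit tensors of border rank greater than $3n$. The nonlinear flattenings of \cite{DM26} escape the barrier for linear ones, but to our knowledge they have not produced such a family.

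We answer this question. Our starting point is an idea of Dvir \cite{Dvi25}: the common kernel of some of the terms in a short decomposition is a subspace that the slices fail to expand. He deduces that suitable dimension expanders have border rank at least $(2-\eps)n$. In $\C^n$ a common kernel may vanish after $n$ terms. We form it instead in $\Lambda(\C^D)\otimes\C^n$, where in degrees near $2D/3$ it survives almost $3n$ terms. A Koszul flattening uses only the dimension of this kernel. We also use the size of its boundary, which turns out to be too small when the tensor has the following property. For an $n\times n$ matrix $M$ we write $\tau(M)=\tr(M)/n$ and $\|M\|_2=\tau(M^*M)^{1/2}$, and $\|M\|_\infty$ is the operator norm.

\begin{define}[mixing]\label{def-mixing}
An $(n,n,n)$-tensor $T$ is {\em $(K,\lambda)$-mixing} if the following hold.
\begin{enumerate}
\item[(a)] $\|\sum_a T_a^*T_a\|_\infty\le K$ and $\|\sum_a T_aT_a^*\|_\infty\le K$.
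\item[(b)] For all $n\times n$ matrices $X,Y,Z$,
$$\Big|\sum_{a,b}X_{ab}\,\tau(T_a^*ZT_bY)-\tau(X)\tau(Y)\tau(Z)\Big|\le\lambda\|X\|_\infty\|Y\|_2\|Z\|_2.$$
\item[(c)] For all vectors $v_a\in\C^n$, $\ \big|\sum_{a,b}\ip{T_av_b}{T_bv_a}\big|\le\lambda\sum_a|v_a|^2$.
\end{enumerate}
A $(D,n,n)$-tensor is {\em weakly $(K,\lambda)$-mixing} if it satisfies (a), (c), and the case of (b) in which $X$ is the $D\times D$ identity (with $\tau(X)=1$).
\end{define}

When $X$ is the identity, (b) says that the slices form a quantum expander \cite{Has07}, the spectral counterpart of a dimension expander (compare \cite{LZ08}). General $X$ asks the same of every large subspace of slices. Condition (c) keeps the slices far from commuting.

\begin{thm}\label{thm-main}
For every $K\ge1$ and $\eps>0$ there is a $\lambda>0$ such that, for all large $n$, every $(K,\lambda)$-mixing $(n,n,n)$-tensor has border rank at least $(13/4-\eps)n$. Furthermore, any $D\ge\eps n$ of its slices form a $(D,n,n)$-tensor of border rank at least $(9/4-\eps)n$.
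\end{thm}

Section~\ref{sec-main} derives the theorem from an isoperimetric inequality, which is proved in Section~\ref{sec-iso}. In Section~\ref{sec-construct} we build mixing tensors by placing small pseudorandom tensors on an expander graph. This gives the following.

\begin{cor}\label{cor-explicit}
For every $\eps>0$ there is an explicit family of $(n,n,n)$-tensors, with entries in $\{0,\pm1\}$, whose border rank is at least $(13/4-\eps)n$ for all large $n$.
\end{cor}

\section{Proof of Theorem~\ref{thm-main}}\label{sec-main}

Let $\Lambda=\bigoplus_p\Lambda^p$ be the exterior algebra of $\C^D$ with its usual inner product. Inner products are conjugate linear in the first argument. Let $c(v)$ be left multiplication by $v\in\C^D$, and write $c_a$ when $v$ is the $a$th basis vector. Thus $c_ac_b+c_bc_a=0$ and $c_ac_b^*+c_b^*c_a=\delta_{ab}$. For a unit vector $e$ put $N_e=c(e)c(e)^*$. Operators on $\Lambda$ and $n\times n$ matrices both act on $\Lambda\otimes\C^n$, where they commute, and we omit the tensor signs. The Koszul flattening of $T$, in all degrees at once, is
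$$\T=\sum_a c_aT_a.$$

Fix $\theta=2/3$ and $\kappa=\theta/(1-\theta)$. For an operator $X$ on $\Lambda\otimes\C^n$, with diagonal block $X^{(p)}$ on $\Lambda^p\otimes\C^n$, define
$$\omega(X)=\frac1n\sum_p\theta^p(1-\theta)^{D-p}\tr X^{(p)},\qquad \ip{X}{Y}=\omega(X^*Y),\qquad \|X\|^2=\ip XX .$$
Note that $\omega(1)=1$. We say that $X$ has {\em shift} $q$ if it raises degrees by $q$. In that case
\begin{equation}\label{eq-cyclic}
\omega(XY)=\kappa^q\,\omega(YX).
\end{equation}
In particular $\|X^*\|^2=\kappa^q\|X\|^2$, and $\omega$ is a trace on operators of shift zero.

A {\em module} is a graded subspace $U\subset\Lambda\otimes\C^n$ preserved by every $c(v)$. Let $P$ be the orthogonal projection onto $U$. The {\em density} of $U$ is $d=\omega(P)$. The {\em influence} of a unit vector $e$ is
$$\Inf_e(U)=\|c(e)^*P-Pc(e)^*\|^2,$$
and the {\em total influence} $I(U)$ is the sum of the influences over an orthonormal basis. Modules play the role of monotone set families, and our first claim is the analog of the Margulis--Russo formula (see \cite{OD14}).

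\begin{claim}\label{cla-russo}
We have $\omega(PN_e)=\theta d+(1-\theta)\Inf_e(U)$. Moreover, if $d$ is regarded as a function of $\theta\in(0,1)$, then $I(U)=\theta d'(\theta)$.
\end{claim}
\begin{proof}
Write $c=c(e)$. Since $PcP=cP$, we have $c^*P-Pc^*=(1-P)c^*P$. By (\ref{eq-cyclic}),
$$\Inf_e(U)=\omega(PN_e)-\omega(cPc^*)=\omega(PN_e)-\kappa\big(d-\omega(PN_e)\big),$$
which is the first formula. Let $N$ be the sum of the $N_e$ over an orthonormal basis. It acts as $p$ on $\Lambda^p$, so $\theta(1-\theta)d'(\theta)=\omega(P(N-\theta D))=(1-\theta)I(U)$.
\end{proof}

Given a decomposition (\ref{eq-decomp}), we form the common kernel
$$U(\ell)=\bigcap_{i=1}^r\ker\big(c(\ell_i)\otimes\beta_i\big).$$
This is a module. Since $\T=\sum_ic(\ell_i)\otimes y_i\beta_i$, it satisfies $\T\,U(\ell)=0$.

\begin{claim}\label{cla-kernel}
The module $U(\ell)$ has density at least $1-(1-\theta)r/n$ and total influence at most $\theta r/n$.
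\end{claim}
\begin{proof}
We may discard the terms with $\ell_i=0$. Let $U_i$ be the intersection of the first $i$ kernels. The kernel of $c(\ell_i)$ on $\Lambda$ is $\ell_i\wedge\Lambda$. Hence $\beta_i$ identifies $U_{i-1}/U_i$ with a graded ideal of $\Lambda/(\ell_i\wedge\Lambda)$, an exterior algebra on $D-1$ generators. Let $k_i(\theta)\in[0,1]$ be the density of this ideal there. Then
$$1-d(\theta)=\frac{1-\theta}{n}\sum_ik_i(\theta),$$
which gives the first bound. Claim~\ref{cla-russo}, with $n=1$, gives $k_i'\ge0$. Therefore $d'(\theta)\le\frac1n\sum_ik_i(\theta)\le r/n$.
\end{proof}

For a linear map $g:\C^D\to\C^{D'}$, let $gT$ be the tensor with slices $(gT)_a=\sum_bg_{ab}T_b$. It has the decomposition (\ref{eq-decomp}) with $g\ell_i$ in place of $\ell_i$. The next lemma removes all influential directions while changing the tensor very little. It is a one-sided version of the normalizations of Kempf--Ness \cite{KN79} and Forster \cite{For02}.

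\begin{lem}\label{lem-spread}
Let $r\le3n$ and $0<\eta\le1$. There is a linear map $g:\C^D\to\C^{D'}$ with $\|g\|_\infty\le1$ and $\tr(g^*g)\ge D-6/\eta^2$ such that all influences of $U(g\ell)$ are at most $\eta$.
\end{lem}
\begin{proof}
By Claim~\ref{cla-kernel}, every module $U(g\ell)$ has total influence at most $2$. Let $d$ be the density of $U=U(\ell)$. For a positive definite $G$ put $g=G^{1/2}$, and let $\Lambda(g)$ be the induced map on $\Lambda$. Then $U(g\ell)=\Lambda(g)U$, so $U(g\ell)$ also has density $d$. Let $\Delta_p(G)$ be the determinant of the compression of $\Lambda(G)$ to the degree $p$ part of $U$, and set
$$\Psi(G)=\frac1n\sum_p\theta^p(1-\theta)^{D-p}\log\Delta_p(G)-\big(\theta d+(1-\theta)\eta\big)\log\det G.$$
For a unit vector $e$ let $G_s=g(1+see^*)g$, so that $\Lambda(G_s)=\Lambda(g)(1+sN_e)\Lambda(g)$. The derivative of $\log\Delta_p(G_s)$ at $s=0$ is $\tr(PN_e)^{(p)}$, where $P$ projects onto $U(g\ell)$. Claim~\ref{cla-russo} now gives
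$$\frac{d}{ds}\Psi(G_s)\Big|_{s=0}=(1-\theta)\big(\Inf_e(U(g\ell))-\eta\big).$$

For $L>1$, let $G$ minimize $\Psi$ on the compact set $1/L\le G\le1$. Let $V$ be the span of its eigenvectors with eigenvalue less than $1$. If $e\in V$, then $G_s$ stays in the set for small $s>0$, so $\Inf_e(U(g\ell))\ge\eta$. It follows that $\dim V\le2/\eta$. If $1/L$ is not an eigenvalue of $G$, then small $s<0$ is allowed for every $e$. All influences are then at most $\eta$, and $\tr G\ge D-2/\eta$, so we are done.

Otherwise, for every $L$ the minimizer has a unit eigenvector $e_L$ with eigenvalue $1/L$. By compactness of the Grassmannians, we can let $L\to\infty$ along a sequence on which $g$, $e_L$ and $P$ converge, say to $\hat g$, $e$ and $\hat P$. The space $H=\ker\hat g$ contains $e$ and has dimension at most $2/\eta$. The equations defining $U(g\ell)$ pass to the limit, so $\hat P\le\bar P$, where $\bar P$ projects onto $U(\hat g\ell)$. Let $\bar d=\omega(\bar P)$. The vectors $\hat g\ell_i$ lie in $H^\perp$, so $U(\hat g\ell)$ is the tensor product of $\Lambda(H)$ with a module over $\Lambda(H^\perp)$. Therefore
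$$\theta d+(1-\theta)\eta\le\omega(\hat PN_e)\le\omega(\bar PN_e)=\theta\bar d,$$
that is, $\bar d\ge d+\eta/2$.

Now replace $\C^D$ by $H^\perp$, replace the $\ell_i$ by their orthogonal projections, and start again. Since $\hat g$ is invertible on $H^\perp$, the new density is $\bar d$. Densities lie in $[0,1]$, so we restart at most $2/\eta$ times. The composition of all the maps used loses at most $4/\eta^2+2/\eta\le6/\eta^2$ in trace.
\end{proof}

The last ingredient says that, for a mixing tensor, a module inside the kernel of $\T$ must have a large boundary.

\begin{lem}\label{lem-iso}
For every $K,\gamma>0$ there is a $\lambda>0$ with the following property. Let $T$ be a weakly $(K,\lambda)$-mixing $(D,n,n)$-tensor. Let $U$ be a module of density $d$ with $\T U=0$, with $I(U)\le2$, and with all influences at most $\lambda$. Then
$$I(U)\ge\min\Big\{\frac1\theta,\ \frac{2d}{1-\theta}\Big\}-\gamma.$$
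\end{lem}

We now prove Theorem~\ref{thm-main}. Assume $\eps<1$. Let $\lambda_0\le1$ be given by Lemma~\ref{lem-iso} for the constants $4K/\eps$ and $\gamma=\eps/2$, and set $\lambda=\eps\lambda_0/4$. Let $T$ be $(2K,2\lambda)$-mixing. We first show that
\begin{equation}\label{eq-restrict}
R(g_0T)\ge(9/4-\eps)n
\end{equation}
whenever $g_0:\C^n\to\C^D$ has orthonormal rows and $D\ge\eps n$.

Take a decomposition of $g_0T$ with $r\le3n$ terms, and apply Lemma~\ref{lem-spread} with $\eta=\lambda_0$. Put $h=gg_0$. Then $\|h\|_\infty\le1$, and $\mu=\tau(h^*h)\ge\eps/2$ for large $n$. The tensor $\mu^{-1/2}hT$ is weakly $(4K/\eps,\lambda_0)$-mixing. Indeed, (a) follows from $h^*h\le1$, (b) follows by taking $X=h^*h$, and (c) follows by using the vectors $v'_b=\sum_a\overline{h_{ab}}\,v_a$. So Lemma~\ref{lem-iso} applies to $U(g\ell)$. Writing $\rho=r/n$ and using Claim~\ref{cla-kernel}, we get
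$$\tfrac23\rho\ \ge\ \min\big\{\tfrac32,\ 6-2\rho\big\}-\eps/2.$$
Whichever term attains the minimum, $\rho\ge9/4-\eps$. This proves (\ref{eq-restrict}).

Next take a shortest decomposition of $T$ itself. It has at least $n$ terms, by (\ref{eq-restrict}) with $g_0=1$. Let $D=\lceil\eps n\rceil$ and choose $g_0$ to annihilate $\ell_1,\ldots,\ell_{n-D}$. Then
$$R(T)\ge n-D+R(g_0T)\ge(13/4-2\eps)n-1.$$

Finally, every tensor close enough to a $(K,\lambda)$-mixing tensor $T$ is $(2K,2\lambda)$-mixing, so the same bound holds for the border rank of $T$. If $g_0$ is a coordinate projection, every tensor close to $g_0T$ equals $g_0T'$ for some $T'$ close to $T$. So (\ref{eq-restrict}) holds for border rank as well. Replacing $\eps$ by $\eps/3$ finishes the proof of Theorem~\ref{thm-main}.

\section{Proof of Lemma~\ref{lem-iso}}\label{sec-iso}

Suppose that the lemma fails for some $K$ and $\gamma$, and take a sequence of counterexamples with $\lambda\to0$. We write $o(1)$ for quantities that tend to zero along the sequence when all auxiliary parameters are fixed. Constants in $O(\cdot)$ depend only on $K$, $\gamma$ and the subscripts. Note that $d\ge\gamma(1-\theta)/2$.

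Call an operator {\em scalar} if it acts only on $\Lambda$. Let $E=\mathrm{id}\otimes\tau$ be the orthogonal projection onto the scalar operators, and put $f=EP$. Thus $0\le f\le1$ and $\omega(f)=d$. If $f$ were constant, the equation $\T P=0$ would force total influence about $1/\theta$. If $f$ varies, one might hope for a contradiction from a Kahn--Kalai--Linial theorem, but that theorem fails for anticommuting variables (see \cite{JLLZ24}). We use a Poincar\'e inequality instead, and show that the two sources of influence add up.

\paragraph{Fourier expansion:} We use a biased form of the standard expansion for fermions (compare \cite{CL93}). For each $a\in[D]$ choose one of the four operators
$$1,\qquad \frac{c_a}{\sqrt{1-\theta}},\qquad\frac{c_a^*}{\sqrt\theta},\qquad\frac{c_ac_a^*-\theta}{\sqrt{\theta(1-\theta)}},$$
and multiply the choices in increasing order of $a$. The products $\chi_u$, for $u\in\{0,1,2,3\}^D$, form an orthonormal basis of the scalar operators. So every operator is $X=\sum_u\chi_u\hat X(u)$ for some matrices $\hat X(u)$, and $\|X\|^2=\sum_u\|\hat X(u)\|_2^2$. Let $|u|$ be the size of $\supp u=\{a:u_a\neq0\}$. We say that $\chi_u$ has {\em type} $(i,j)$ if it contains $i$ of the $c_a$ and $j$ of the $c_a^*$, where the fourth operator counts as one of each. For $X$ of shift zero, $X_m$ denotes its part of type $(m,m)$.

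For $X$ of shift $q$ define
$$\partial_aX=c_a^*X-(-1)^qXc_a^*,\qquad\bar\partial_aX=c_aX-(-1)^qXc_a.$$
These obey the Leibniz rule with signs, and they commute with $E$ and with multiplication by matrices. Up to sign, $\sqrt{1-\theta}\,\partial_a$ deletes $c_a$ from each $\chi_u$ containing it, and kills the other $\chi_u$. Hence, for $X$ of shift zero,
\begin{equation}\label{eq-influence}
I(X):=\sum_a\|\partial_aX\|^2=\frac1{1-\theta}\sum_mm\|X_m\|^2.
\end{equation}
In particular $I(P)=I(U)$. For Hermitian $X$ of shift zero we have $\bar\partial_aX=-(\partial_aX)^*$. By (\ref{eq-cyclic}), the adjoint of $\partial_a$ is $\partial_a^*X=c_aX+(-1)^q\kappa Xc_a$, and expanding gives
\begin{equation}\label{eq-car}
\partial_a\partial_b^*+\partial_b^*\partial_a=\delta_{ab}/(1-\theta).
\end{equation}

Applying weak mixing to each Fourier coefficient, we get
\begin{gather}
\Big\|\sum_aT_aXT_a^*-EX\Big\|\le\lambda\|X\|,\qquad\Big\|\sum_aT_a^*T_a-1\Big\|\le\lambda,\label{eq-twirl}\\
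\Big|\sum_{a,b}\ip{T_aY_b}{T_bY_a}\Big|\le\lambda\sum_a\|Y_a\|^2\label{eq-cross}
\end{gather}
for all operators $X$ and $Y_1,\ldots,Y_D$. Taking $v_a=\overline{y_a}\,v$ in (c) also gives
\begin{equation}\label{eq-slice}
\Big\|\sum_ay_aT_a\Big\|_\infty\le\sqrt\lambda\,|y|\qquad(y\in\C^D).
\end{equation}

We need two general estimates. The first is a gradient bound for the noise operator, of the kind used in \cite{RWZ22}. The second is a variant of the Bonami lemma (see \cite{OD14}).

\begin{claim}\label{cla-gradient}
Let $0<t<1$ and $P^t=\sum_mt^mP_m$. Then $\big\|\sum_a(\partial_aP^t)(\partial_aP^t)^*\big\|_\infty\le\frac{1}{\theta(1-t)}$.
\end{claim}
\begin{proof}
Work in $\Lambda(\C^D\oplus\C^D)=\Lambda\otimes\Lambda$, and call the new generators $c_a'$. The substitution $c_a\mapsto\sqrt t\,c_a+\sqrt{1-t}\,c_a'$ preserves the anticommutation relations, so it maps $P$ to a projection $Y$. Expand $Y=\sum_uY_u\chi'_u$ in the primed basis, with coefficients $Y_u$ in the original algebra. Substituting in each monomial shows that the term involving $c_a'$ and no other primed operator is $-\sqrt{(1-t)/t}\,(\partial_aP^t)c_a'$. Let $E'$ apply $\omega$ to the second copy of $\Lambda$. This map is positive and unital, and $E'(\chi'_u\chi_v'^*)=0$ for $u\ne v$. Since $\omega(c_ac_a^*)=\theta$, we obtain
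$$1\ge E'(YY^*)\ge\theta\,\frac{1-t}{t}\sum_a(\partial_aP^t)(\partial_aP^t)^*.\qedhere$$
\end{proof}

\begin{claim}\label{cla-bonami}
Suppose that $\hat M(v)=0$ whenever $|v|>s$. Then, for every operator $Q$,
$$\sum_a\|E(QT_aM)\|^2\le O_s(\lambda)\,\|M\|^2\sum_u(1+|u|)^{2s}\|\hat Q(u)\|_2^2.$$
\end{claim}
\begin{proof}
Put $q_u=\|\hat Q(u)\|_2$ and $m_v=\|\hat M(v)\|_2$. By (\ref{eq-slice}), the vector $\big(\tau(\hat Q(u)T_a\hat M(v))\big)_a$ has length at most $\sqrt\lambda\,q_um_v$. So the left side is at most
$$\lambda\sum_z\Big(\sum_{u,v}|\ip{\chi_z}{\chi_u\chi_v}|\,q_um_v\Big)^2.$$
Up to sign, $\ip{\chi_z}{\chi_u\chi_v}$ is a product over the $D$ variables. It is therefore $O_s(1)$. It vanishes unless $z$ agrees with $u$ outside $\supp v$ and $\supp u\setminus\supp z=\supp v\setminus\supp z$.

Let $u',v'$ be the restrictions of $u,v$ to $\supp z$. Let $\tilde q(u')^2$ be the sum of $q_u^2$ over all $u$ extending $u'$ by at most $s$ variables, and define $\tilde m(v')$ in the same way. For fixed $z,u',v'$, the words $u$ and $v$ add the same set of at most $s$ variables. Cauchy--Schwarz over this set bounds the sum of $q_um_v$ by $3^s\tilde q(u')\tilde m(v')$. Each $z$ admits $O_s((1+|z|)^s)$ pairs $(u',v')$, and $|z|\le|u'|+s$. Each pair $(u',v')$ admits at most $4^s$ words $z$. Another application of Cauchy--Schwarz bounds the whole expression by
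$$O_s(\lambda)\sum_{u',v'}(1+|u'|)^s\,\tilde q(u')^2\,\tilde m(v')^2.$$
Finally, each $u$ extends at most $(1+|u|)^s$ words $u'$, and each $v$ extends at most $2^s$ words $v'$.
\end{proof}

\paragraph{Using the hypotheses on $U$:} Set
$$D_a=\partial_aP=(1-P)c_a^*P,\qquad J=\sum_aD_aT_a^*,\qquad Q=\sum_a(\partial_aP^t)T_a^*,$$
where $0<t<1$ will be chosen later. The operator $J$ measures how well the boundary of $U$ is aligned with the slices, and $Q$ is a smoothed version of it. Since $\|\partial_af\|\le\|D_a\|$, the Leibniz rule shows that $I(p(f))$ and $I(p(f)P)$ are $O_p(1)$ for every polynomial $p$.

\begin{claim}\label{cla-aligned}
For every continuous $h:[0,1]\to[0,\infty)$,
\begin{equation}\label{eq-JJ}
\omega\big(J^*J\,h(f)\big)=\omega\big(fh(f)\big)/\theta+o(1).
\end{equation}
Moreover $\|Q\|_\infty=O_t(1)$, $\|J-Q\|^2=O(1-t)+o(1)$, and $\sum_u(1+|u|)^{2s}\|\hat Q(u)\|_2^2=O_{s,t}(1)$ for every $s$.
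\end{claim}
\begin{proof}
For $X$ of shift zero let
$$\cC X=\sum_aT_a\partial_a^*X=\T X+\kappa\sum_aT_aXc_a.$$
By (\ref{eq-car}),
\begin{equation}\label{eq-isometry}
\|\cC X\|^2=\frac1{1-\theta}\sum_a\|T_aX\|^2-\sum_{a,b}\ip{T_a\partial_bX}{T_b\partial_aX},
\end{equation}
and by (\ref{eq-cross}) the last sum is at most $\lambda I(X)$ in absolute value. Since $\T P=0$, we have $J^*=\sum_aT_aPc_a=\cC P/\kappa$.

Let $p$ be a real polynomial and $B=p(f)$. The operator $BP$ has bounded operator norm and bounded total influence. So (\ref{eq-isometry}) and (\ref{eq-twirl}) give
$$\|\cC(BP)\|^2=\frac{\omega(fB^2)}{1-\theta}+o(1).$$
On the other hand, $\cC(BP)=\T BP+\kappa BJ^*$. Here $\T BP=\big(\sum_aT_a\bar\partial_aB\big)P$, which has norm $o(1)$ by (\ref{eq-slice}) applied to each Fourier coefficient. Also $\|BJ^*\|^2=\omega(J^*JB^2)/\kappa$. As $\kappa(1-\theta)=\theta$, this proves (\ref{eq-JJ}) for $h=p^2$. In particular $\|J\|=O(1)$, and the general case follows by approximating $\sqrt h$ uniformly by polynomials.

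The bound on $\|Q\|_\infty$ follows from Claim~\ref{cla-gradient} and condition (a). Let $J_m$ be the part of $J$ of type $(m-1,m)$. Then $Q=\sum_mt^mJ_m$, which gives the bound on the coefficients of $Q$. Comparing types in $J^*=\cC P/\kappa$ gives $J_{m+1}^*=\cC P_m/\kappa$. By (\ref{eq-isometry}), $\|J_{m+1}\|^2\le(K+\lambda m)\|P_m\|^2/\theta$. Since $\sum_m(m+1)\|P_m\|^2=O(1)$, we get
$$\|J-Q\|^2\le\frac1\theta\sum_m(1-t^{m+1})^2(K+\lambda m)\|P_m\|^2=O(1-t)+O(\lambda).\qedhere$$
\end{proof}

The next claim is the only place where the individual influences are used.

\begin{claim}\label{cla-level}
For every continuous real function $h$ on $[0,1]$, the part of $h(f)$ of type $(1,1)$ has norm $o(1)$.
\end{claim}
\begin{proof}
By uniform approximation and linearity, it suffices to treat $X=f^k$ with $k\ge1$. The decomposition $X=\sum_mX_m$ does not depend on the orthonormal basis of $\C^D$, since it is the spectral decomposition for $\sum_a\partial_a^*\partial_a$. As $X$ is Hermitian and scalar, we can choose the basis so that $X_1=\sum_ay_a(c_ac_a^*-\theta)$. Then $y_a=\omega(\bar\partial_a\partial_aX)$.

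Using $(1-P)c_aP=0$ and $c_ac_a^*+c_a^*c_a=1$, one computes
$$\bar\partial_a\partial_aP=D_aD_a^*+D_a^*D_a\ge0.$$
Expand $\bar\partial_a\partial_a(f^k)$ by the Leibniz rule. The terms in which both derivatives fall on one factor contribute $k\,\omega(f^{k-1}\bar\partial_a\partial_aP)=O_k(\|D_a\|^2)$ to $y_a$. Each other term contributes $O(\|\partial_af\|^2)=O(\|D_a\|^2)$. Hence $\|X_1\|^2\le O_k(1)\sum_a\|D_a\|^4=O_k(\lambda)$.
\end{proof}

\paragraph{Adding the two contributions:} Fix $0<\zeta<1$ and set
$$g=(f+\zeta)^{1/2},\qquad b=\omega(fg^{-1}),\qquad\alpha=b/d.$$
We have $0\le b\le\omega(f^{1/2})\le\sqrt d$, so $\alpha=O(1)$ and $\phi=b^2/d$ lies in $[0,1]$. Split $D_a=Z_a+W_a$, where $Z_a=\alpha Qg^{-1}T_aP$. Then
\begin{equation}\label{eq-split}
I(U)=\Big(2\,\mathrm{Re}\sum_a\ip{Z_a}{D_a}-\sum_a\|Z_a\|^2\Big)+\sum_a\|W_a\|^2.
\end{equation}

Since $D_aP=D_a$, we have $\sum_a\ip{Z_a}{D_a}=\alpha\,\omega(Q^*Jg^{-1})$. By (\ref{eq-twirl}) and the bound on $\|Q\|_\infty$,
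$$\sum_a\|Z_a\|^2=\alpha^2\omega\Big(g^{-1}Q^*Qg^{-1}\sum_aT_aPT_a^*\Big)=\alpha^2\omega(Q^*Qfg^{-2})+o(1).$$
Replace $Q$ by $J$ in both expressions, apply (\ref{eq-JJ}), and use $f^2g^{-2}\le f$. Up to an error of $O_\zeta(\sqrt{1-t})+o(1)$, the bracket in (\ref{eq-split}) is at least
\begin{equation}\label{eq-first}
(2\alpha b-\alpha^2d)/\theta=\phi/\theta.
\end{equation}

We turn to $W_a$, which also satisfies $W_aP=W_a$. For a scalar operator $X$ we therefore have $\ip{XP}{W_a}=\ip{X}{EW_a}$, while $\|XP\|^2=\omega(X^*Xf)\le\|Xg\|^2$. Taking $X=(EW_a)g^{-2}$ and applying Cauchy--Schwarz gives
\begin{equation}\label{eq-W}
\|W_a\|\ge\|(EW_a)g^{-1}\|.
\end{equation}
Here $EW_a=\partial_af-\alpha E(QT_aM)$, with $M=g^{-1}P$.

We claim that $\sum_a\|E(QT_aM)\|^2=o(1)$. Given $\delta>0$, approximate $g^{-1}$ by a polynomial in $f$, and then discard the terms of high type using (\ref{eq-influence}). This gives an $M'$ with $\|M-M'\|\le\delta$ whose coefficients vanish for $|v|>s$, where $s=O_{\zeta,\delta}(1)$. By Claims~\ref{cla-bonami} and~\ref{cla-aligned}, the sum for $M'$ is $o(1)$. The sum for $M-M'$ is at most $K\|Q\|_\infty^2\delta^2$. Since $\delta$ is arbitrary, the claim follows.

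The Leibniz rule gives $(\partial_af)g^{-1}=\partial_ag+g(\partial_ag)g^{-1}$. The two summands have inner product $\|g^{1/2}(\partial_ag)g^{-1/2}\|^2\ge0$, so $\|(\partial_af)g^{-1}\|\ge\|\partial_ag\|$. Together with (\ref{eq-W}), this yields $\sum_a\|W_a\|^2\ge I(g)-o(1)$. (This step is modeled on the monotonicity of skew information \cite{Lie73}.) Now $g$ is scalar, so its part of type $(0,0)$ is the number $\omega(g)\le b+\sqrt\zeta$. Its part of type $(1,1)$ is $o(1)$ by Claim~\ref{cla-level}. Hence (\ref{eq-influence}) gives
\begin{equation}\label{eq-second}
I(g)\ge\frac{2\big(\omega(g^2)-\omega(g)^2\big)}{1-\theta}-o(1)\ge(1-\phi)\frac{2d}{1-\theta}-O(\sqrt\zeta)-o(1).
\end{equation}
Combining (\ref{eq-split}), (\ref{eq-first}) and (\ref{eq-second}), we arrive at
$$I(U)\ge\phi\cdot\frac1\theta+(1-\phi)\frac{2d}{1-\theta}-O(\sqrt\zeta)-O_\zeta(\sqrt{1-t})-o(1).$$
Choose $\zeta$ small and then $t$ close to $1$, so that these two errors total less than $\gamma/2$. This contradicts the choice of the sequence, and Lemma~\ref{lem-iso} follows.

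\section{Constructing mixing tensors}\label{sec-construct}

To deduce Corollary~\ref{cor-explicit}, we construct $(K,\lambda)$-mixing tensors for an absolute constant $K$ and any fixed $\lambda>0$. In the manner of Tanner codes \cite{Tan81}, we attach a small tensor to each vertex of an expander. The small tensors must be pairwise uncorrelated, and we find them by a greedy search.

Let $w=k\nu$. For $G,G'\in\C^\nu\otimes\C^w\otimes\C^w$, write
$$[G,G'](X,Y,Z)=\frac{1}{\nu w^2}\ip{G}{(X\otimes Y\otimes Z)G'}.$$
Let $G'^{\sw}$ be $G'$ with its first two factors exchanged. We define $[G,G'^{\sw}]$ by the same formula, where now $X$ is $\nu\times w$ and $Y$ is $w\times\nu$. For the matrices appearing in these brackets, $\tau$ is the normalized trace, $\|M\|_1=\tr|M|/w$ and $\|M\|_2^2=\tr(M^*M)/w$.

\begin{lem}\label{lem-gadgets}
There is an absolute constant $C\ge1$ such that, for every integer $k\ge1$ and every $\eta>0$, the following holds for some $C'$. Given $3\le m\le n$ and $\nu=\lceil C'(\log n)^{1/3}\rceil$, one can compute in time polynomial in $n$ tensors $G_1,\ldots,G_m$ with $\pm1$ entries such that, for all $i,j$ and all $X,Y,Z$,
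\begin{align}
|G_i(x,y,z)|&\le C\sqrt w\quad\text{for all unit vectors }x,y,z,\label{eq-g1}\\
\big|[G_i,G_j](X,Y,Z)-\delta_{ij}\tau(X)\tau(Y)\tau(Z)\big|&\le\eta\|X\|_\infty\|Y\|_2\|Z\|_2,\label{eq-g2}\\
\big|[G_i,G_j^{\sw}](X,Y,Z)\big|&\le\eta\|X\|_2\|Y\|_2\|Z\|_\infty.\label{eq-g3}
\end{align}
\end{lem}
\begin{proof}
We first show that it suffices to obtain (\ref{eq-g1}) together with a bound $\eta_0$ on the left sides of (\ref{eq-g2}) and (\ref{eq-g3}) for contractions $X,Y,Z$, where $\eta_0$ depends only on $k$ and $\eta$. By (\ref{eq-g1}) and the singular value decomposition, the left side of (\ref{eq-g2}) is at most $(C^2k+1)\|X\|_\infty\|Y\|_1\|Z\|_1$. A matrix with $\|Y\|_2\le1$ splits as $Y'+Y''$ with $\|Y'\|_\infty\le s$, $\|Y'\|_1\le1$ and $\|Y''\|_1\le1/s$, by separating the singular values larger than $s$. Splitting both $Y$ and $Z$ gives (\ref{eq-g2}) with the constant $\eta_0s^2+2(C^2k+1)/s$. This is at most $\eta$ for suitable $s$ and $\eta_0$. The same argument, splitting $X$ and $Y$, gives (\ref{eq-g3}).

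Suppose that $G_1,\ldots,G_{i-1}$ have been found. Let $G_i$ be a uniformly random sign tensor, and put $N=\nu w^2$. Hoeffding's inequality and a union bound over nets of size $e^{O(w)}$ give (\ref{eq-g1}), even with $C/2$ in place of $C$, with probability at least $3/4$.

Now fix contractions $X,Y,Z$. For $j<i$, the two brackets are linear forms in $G_i$ with coefficient vectors of length at most $N^{-1/2}$. For $j=i$, they are quadratic forms whose matrices have operator norm at most $1/N$. Their means are then $\tau(X)\tau(Y)\tau(Z)$ and $\tr(XY)\tr(Z)/N$, and the latter is at most $1/w$ in absolute value. By Hoeffding's inequality and the Hanson--Wright inequality \cite{RV13}, each bracket is within $\eta_0/10$ of its mean, except with probability $O(e^{-\Omega(\eta_0^2N)})$. The contractions have $(1/10)$-nets of size $e^{O(w^2)}$ in operator norm, and the maximum of a trilinear form is at most $10/7$ times its maximum on these nets. For large $C'$ we have $m\,e^{O(w^2)-\Omega(\eta_0^2\nu w^2)}<1/4$ and $1/w\le\eta_0/10$. So some $G_i$ satisfies the conditions for all $j\le i$, with a factor of two to spare. The conditions with $i$ and $j$ exchanged follow by taking adjoints.

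Each maximum can be estimated within a factor of two on a grid of size $e^{O(w^2\log w)}$. Since $N=O_{k,\eta}(\log n)$, we can test all $2^N$ candidates for $G_i$ in polynomial time.
\end{proof}

Let $\Gamma$ be a simple $k$-regular graph on $[m]$ whose normalized adjacency matrix $A$ has all nontrivial eigenvalues at most $\lambda/6$ in absolute value. Take $G_1,\ldots,G_m$ satisfying (\ref{eq-g1})--(\ref{eq-g3}) with $\eta=\lambda/(2k)$. Let $G_{i,\alpha}$, for $\alpha\in[\nu]$, be the slices of $G_i$, with rows indexed by its third factor. Let $V_i:\C^w\to\C^{[m]\times[\nu]}$ be the inclusion of the coordinates $\Gamma(i)\times[\nu]$, where $\Gamma(i)$ is the set of neighbors of $i$. Note that $\sum_iV_iV_i^*=k$. Define an $(m\nu,m\nu,m\nu)$-tensor by
$$T_{(i,\alpha)}=\frac1w\,V_iG_{i,\alpha}V_i^*.$$

\begin{lem}\label{lem-mixing}
The tensor $T$ is $(C^2,\lambda)$-mixing.
\end{lem}
\begin{proof}
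By (\ref{eq-g1}), $\|G_{i,\alpha}\|_\infty\le C\sqrt w$. So both sums in (a) have norm at most $k\nu C^2w/w^2=C^2$.

For (b), let $X^{ij}$ be the $\nu\times\nu$ blocks of $X$, and put $Y^{ij}=(V_j^*YV_i)^{\mathsf T}$ and $Z^{ij}=V_i^*ZV_j$. Then
$$\sum_{a,b}X_{ab}\,\tau(T_a^*ZT_bY)=\frac1m\sum_{i,j}[G_i,G_j](X^{ij},Y^{ij},Z^{ij}).$$
We have $\sum_{i,j}\|Y^{ij}\|_2^2=km\|Y\|_2^2$, and likewise for $Z$. By (\ref{eq-g2}) and Cauchy--Schwarz, the right side is within $\eta k\|X\|_\infty\|Y\|_2\|Z\|_2$ of
$$\frac1m\sum_ix(i)\,(Ay)(i)\,(Az)(i),$$
where $x,y,z$ list the normalized traces of the $\nu\times\nu$ diagonal blocks of $X,Y,Z$. The vector $x$ has mean $\tau(X)$ and entries bounded by $\|X\|_\infty$. The vector $Ay-\tau(Y)$ has root mean square at most $\lambda\|Y\|_2/6$, and likewise for $z$. So the last display is within $(\lambda/2)\|X\|_\infty\|Y\|_2\|Z\|_2$ of $\tau(X)\tau(Y)\tau(Z)$.

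For (c), let $s_i^2=\sum_\alpha|v_{(i,\alpha)}|^2$. The terms with $a\in\{i\}\times[\nu]$ and $b\in\{j\}\times[\nu]$ sum to $\nu\,[G_i,G_j^{\sw}](X,Y,V_i^*V_j)$. Here the rows of $X$ are the vectors $V_j^*v_{(i,\alpha)}$, and the columns of $Y$ are the conjugates of the vectors $V_i^*v_{(j,\alpha)}$. By (\ref{eq-g3}), this is at most $\eta s_is_j/k$ in absolute value. It vanishes unless $\Gamma(i)$ meets $\Gamma(j)$, which happens for at most $k^2$ values of $j$ for each $i$. The total is therefore at most $\eta k\sum_is_i^2\le\lambda\sum_a|v_a|^2$.
\end{proof}

It remains to choose the graph. Fix a prime $p\equiv1\pmod4$ with $2\sqrt p/(p+1)\le\lambda/6$, and let $k=p+1$. For every large prime $q\equiv1\pmod{4p}$, Lubotzky, Phillips and Sarnak \cite{LPS88} give a simple $k$-regular graph on $m=q(q^2-1)/2$ vertices, computable in polynomial time, whose nontrivial eigenvalues are at most $2\sqrt p$ in absolute value. By the prime number theorem in arithmetic progressions, we can choose $q$ so that $(1-o(1))n\le m\nu\le n$. The tensor $wT$, padded with zeros, is an $(n,n,n)$-tensor with entries in $\{0,\pm1\}$. Lemma~\ref{lem-mixing} and Theorem~\ref{thm-main}, applied with $K=C^2$ and $\eps/2$, now give Corollary~\ref{cor-explicit}.

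\paragraph{Limitations:} The exponent in the running time depends on $\eps$. The proof uses inner products throughout, and we make no claim about positive characteristic. The constant $9/4$ is where the two terms of Lemma~\ref{lem-iso} meet, and we have no reason to think it is optimal. A superlinear lower bound remains open.

\begin{thebibliography}{GMOW19}

\bibitem[AFT11]{AFT11} B.~Alexeev, M.~Forbes and J.~Tsimerman. Tensor rank: some lower and upper bounds. In {\em CCC}, 2011.

\bibitem[BL16]{BL16} M.~Bl\"aser and V.~Lysikov. On degeneration of tensors and algebras. arXiv:1606.04253, 2016.

\bibitem[CL93]{CL93} E.~Carlen and E.~Lieb. Optimal hypercontractivity for Fermi fields and related non-commutative integration inequalities. {\em Comm. Math. Phys.}, 155, 1993.

\bibitem[DM26]{DM26} M.~Dole\v{z}\'alek and M.~Micha{\l}ek. Nonlinear methods for tensors: determinantal equations for secant varieties beyond cactus. arXiv:2602.12762, 2026.

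\bibitem[Dvi25]{Dvi25} Z.~Dvir. Tensor rank and dimension expanders. arXiv preprint, November 2025.

\bibitem[EGOW18]{EGOW18} K.~Efremenko, A.~Garg, R.~Oliveira and A.~Wigderson. Barriers for rank methods in arithmetic complexity. In {\em ITCS}, 2018.

\bibitem[For02]{For02} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. {\em J. Comput. System Sci.}, 65, 2002.

\bibitem[GMOW19]{GMOW19} A.~Garg, V.~Makam, R.~Oliveira and A.~Wigderson. More barriers for rank methods, via a ``numeric to symbolic'' transfer. In {\em FOCS}, 2019.

\bibitem[Has07]{Has07} M.~Hastings. Random unitaries give quantum expanders. arXiv:0706.0556, 2007.

\bibitem[JLLZ24]{JLLZ24} Y.~Jiao, W.~Lin, S.~Luo and D.~Zhou. Quantum KKL-type inequalities revisited. arXiv:2411.12399, 2024.

\bibitem[KN79]{KN79} G.~Kempf and L.~Ness. The length of vectors in representation spaces. In {\em Algebraic Geometry}, Lecture Notes in Math. 732, 1979.

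\bibitem[Lan15]{Lan15} J.~M. Landsberg. Nontriviality of equations and explicit tensors in $\C^m\otimes\C^m\otimes\C^m$ of border rank at least $2m-2$. {\em J. Pure Appl. Algebra}, 219, 2015.

\bibitem[Lie73]{Lie73} E.~Lieb. Convex trace functions and the Wigner--Yanase--Dyson conjecture. {\em Adv. Math.}, 11, 1973.

\bibitem[LM18]{LM18} J.~M. Landsberg and M.~Micha{\l}ek. A $2n^2-\log_2(n)-1$ lower bound for the border rank of matrix multiplication. {\em IMRN}, 2018. arXiv:1608.07486.

\bibitem[LM25]{LM25} J.~M. Landsberg and M.~Micha{\l}ek. Towards finding hay in a haystack: explicit tensors of border rank greater than $2.02m$ in $\C^m\otimes\C^m\otimes\C^m$. {\em Theory of Computing}, 2025. arXiv:1912.11927.

\bibitem[LO15]{LO15} J.~M. Landsberg and G.~Ottaviani. New lower bounds for the border rank of matrix multiplication. {\em Theory of Computing}, 11, 2015.

\bibitem[Lov26]{Lov26} B.~Lovitz. Explicit tensors beyond the linear flattening barrier. arXiv:2610.08504, 2026.

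\bibitem[LPS88]{LPS88} A.~Lubotzky, R.~Phillips and P.~Sarnak. Ramanujan graphs. {\em Combinatorica}, 8, 1988.

\bibitem[LZ08]{LZ08} A.~Lubotzky and E.~Zelmanov. Dimension expanders. {\em J. Algebra}, 319, 2008.

\bibitem[O'D14]{OD14} R.~O'Donnell. {\em Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[RV13]{RV13} M.~Rudelson and R.~Vershynin. Hanson--Wright inequality and sub-gaussian concentration. {\em Electron. Commun. Probab.}, 18, 2013.

\bibitem[RWZ22]{RWZ22} C.~Rouz\'e, M.~Wirth and H.~Zhang. Quantum Talagrand, KKL and Friedgut's theorems and the learnability of quantum Boolean functions. arXiv:2209.07279, 2022.

\bibitem[Tan81]{Tan81} R.~M. Tanner. A recursive approach to low complexity codes. {\em IEEE Trans. Inform. Theory}, 27, 1981.

\end{thebibliography}

\end{document}
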